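\documentclass[11pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Sym}{\operatorname{Sym}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Generic length functions and unbounded Cayley graphs of countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Jarnevic, Osin, and Oyakawa proved that a generic integer-valued length function on a countable mixed identity free group is a word length whose Cayley graph is the universal graph of Moss. They deduced that such a group has an unbounded Cayley graph. We prove their theorem under a much weaker hypothesis, which only involves the equations whose star graphs fail a certain cycle condition. It holds for all highly transitive groups and for direct sums and central extensions of mixed identity free groups, and it is necessary for acylindrically hyperbolic and for virtually abelian groups. From the corollary we remove the hypothesis altogether: every countably infinite group has a Cayley graph of infinite diameter. This answers a question of Bergman.
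\end{abstract}

\section{Introduction}

By a \emph{length function} on a group $G$ we mean a map $\ell\colon G\to\NN\cup\{0\}$ that vanishes exactly at $1$ and satisfies $\ell(g^{-1})=\ell(g)$ and $\ell(gh)\le \ell(g)+\ell(h)$. For $Y\subseteq G$, we write $|g|_Y$ for the least length of a word in $Y^{\pm1}$ representing $g$, with $|g|_Y=\infty$ if $g\notin\la Y\ra$. If $Y$ generates $G$, then $|\cdot|_Y$ is called a \emph{word length}. For countable $G$, pointwise convergence turns the set $L(G)$ of all length functions into a Polish space. A property is \emph{generic} if it holds on a comeager subset of $L(G)$.

Moss \cite{M} showed that there is a unique countable connected graph $U$ that contains isometric copies of all finite connected graphs and in which all isometries between finite sets of vertices extend to automorphisms. A group $G$ is \emph{mixed identity free} (\emph{MIF}) if no non-trivial $w(x)\in G\ast\la x\ra$ vanishes identically on $G$. Jarnevic, Osin, and Oyakawa \cite{JOO} proved that every countable MIF group has the following property.
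\begin{enumerate}
\item[(U)] A generic length function on $G$ is a word length, and its Cayley graph is isomorphic to $U$.
\end{enumerate}
In particular, such a group has an unbounded Cayley graph. They also gave examples of infinite groups without (U). In this paper we weaken the hypothesis of their theorem and eliminate the hypothesis of its corollary.

It turns out that many mixed identities do not interfere with (U). We recognize them by means of star graphs, a standard tool in the theory of relative presentations \cite{BP}. An \emph{equation} over $G$ is a formal word
\begin{equation}\label{Eq:w}
w=x^{\e_1}c_1x^{\e_2}c_2\cdots x^{\e_m}c_m,\qquad m\ge 1,\quad \e_j=\pm1,\quad c_j\in G,
\end{equation}
not necessarily reduced. Its \emph{solutions} are the elements $g\in G$ with $w(g)=1$. The \emph{star graph} of $w$ has two vertices, $1$ and $-1$. For each $j$ modulo $m$, it has an edge $e_j$ going from $\e_j$ to $-\e_{j+1}$ and labelled by $c_j$. A \emph{circuit} is a closed path that uses no edge twice. Its \emph{label} is the product of the labels along it, where an edge traversed backwards contributes the inverse of its label. We call $z\in G$ \emph{semi-central} if all its conjugates belong to $\{z,z^{-1}\}$.

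\begin{defn}\label{Def:bal}
An equation is \emph{balanced} if, for each edge $e$ of its star graph, there are pairwise edge-disjoint circuits $T_0,\ldots,T_r$ ($r\ge 0$) such that $T_0$ passes through $e$, the labels of $T_1,\ldots,T_r$ are semi-central, and the product of the labels of $T_0,\ldots,T_r$ is $1$. A group is \emph{weakly MIF} if it is not a finite union of solution sets of unbalanced equations.
\end{defn}

For instance, $[u^x,v]=x^{-1}u^{-1}xv^{-1}x^{-1}uxv$ is balanced for all $u$, $v$: there are loops labelled $u^{\pm1}$ at one vertex and loops labelled $v^{\pm1}$ at the other. Here and below, $a^b=b^{-1}ab$. The \emph{conjugacy action} of $G$ on $L(G)$ is given by $(g\circ\ell)(h)=\ell(h^g)$.

\begin{thm}\label{main1}
Every countable weakly MIF group $G$ has property {\rm (U)}. Moreover, the conjugacy action of $G$ on $L(G)$ is topologically transitive if and only if $1$ is the only semi-central element of $G$.
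\end{thm}

The other results of \cite{JOO} on MIF groups are derived there from these two conclusions, so they extend as well. Thus a countable weakly MIF group has $2^{\aleph_0}$ non-equivalent regular representations by automorphisms of $U$. If it has no non-trivial semi-central elements, then $L(G)$ has a comeager elementary equivalence class. The next theorem shows how much larger the new class of groups is.

\begin{thm}\label{main2}
A countable group $G$ is weakly MIF in each of the following cases.
\begin{enumerate}
\item[(a)] $G/K$ is MIF for some normal subgroup $K$ consisting of semi-central elements. This includes MIF groups and their central extensions.
\item[(b)] $G$ is the direct sum of a non-empty family of MIF groups.
\item[(c)] $G$ is highly transitive, i.e., it has a faithful action on an infinite set that is $n$-transitive for all $n$.
\item[(d)] $G$ acts faithfully by homeomorphisms on a non-empty Hausdorff space $\Omega$ without isolated points, and for all non-empty open $V,V'\subseteq\Omega$ some element of $G$ maps $\Omega\setminus V$ into $V'$.
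\item[(e)] $G$ is infinite of exponent $2$, or $G$ is $A$ or $A\rtimes\ZZ/2\ZZ$, where $A$ is abelian of unbounded exponent and $\ZZ/2\ZZ$ acts by inversion.
\end{enumerate}
\end{thm}

Examples include $F_2\times\ZZ$, $F_2\times F_2$, the group of finitary permutations of $\NN$, Thompson's group $T$, and the infinite dihedral group. The abelian part of (e) is included for completeness. Urysohn metrics on such groups were constructed by Cameron and Vershik \cite{CV}, Niemiec \cite{Ni}, and Doucha \cite{D}; see also \cite[Remark 3.5]{JOO}.

For two large classes, which together contain all infinite hyperbolic groups, Theorem \ref{main1} is optimal. Recall that an acylindrically hyperbolic group has a unique maximal finite normal subgroup, called its \emph{finite radical} \cite{DGO}.

\begin{thm}\label{main3}
Let $G$ be a countably infinite group that is acylindrically hyperbolic or virtually abelian. Then $G$ has property {\rm (U)} if and only if it is weakly MIF. In the first case, this happens exactly when the finite radical consists of semi-central elements. In the second case, it happens exactly for the groups in Theorem \ref{main2}{\rm (e)}.
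\end{thm}

We do not know whether (U) implies weak MIF for all countable groups. Some condition on equations is needed even for finitely generated torsion-free groups in which all non-trivial conjugacy classes are infinite (Example \ref{Ex:wr}).

We now turn to unbounded Cayley graphs. There are uncountable groups all of whose Cayley graphs have finite diameter; examples are due to Shelah \cite{Sh} and Bergman \cite{B}. Bergman \cite[Section 3]{B} asked whether a countably infinite group can have this property, and the question is recorded as open in \cite{LW, JOO}. Apart from finitely generated groups and MIF groups, it was known that there are no such examples among subgroups of compact groups and virtually solvable groups \cite{LW}, or among general and special linear groups over fields \cite{Sch}. We settle the question in general.

\begin{thm}\label{main4}
Every countably infinite group $G$ has an unbounded Cayley graph. More precisely, there are a generating set $X$ of $G$ and elements $g_1,g_2,\ldots\in G$ such that
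\begin{equation}\label{Eq:indep}
|g_n|_{X\cup\{g_i\,\mid\, i\ne n\}}>n\qquad\forall\, n\in\NN.
\end{equation}
\end{thm}

Write $\ell_1\preccurlyeq\ell_2$ if $\ell_1\le C\ell_2$ for some constant $C$. The following was obtained in \cite{JOO} for MIF groups.

\begin{cor}\label{Cor:many}
Every countably infinite group has $2^{\aleph_0}$ pairwise $\preccurlyeq$-incomparable word lengths.
\end{cor}

Word lengths need not be dense in $L(G)$, so Theorem \ref{main4} requires a different method. In the hardest case, we use ultrafilters to replace each element of $G$ by a tuple generating it, in such a way that any $d$ entries of the tuple carry no information about the element. The construction resembles the iteration of a secret sharing scheme.

Section \ref{Sec:Prelim} collects preliminary facts. Theorem \ref{main1} is proved in Section \ref{Sec:Gen}, and Theorems \ref{main2} and \ref{main3} in Section \ref{Sec:Ex}. Section \ref{Sec:Unb} contains the proofs of Theorem \ref{main4} and Corollary \ref{Cor:many}; it is independent of Sections \ref{Sec:Gen} and \ref{Sec:Ex}.

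\section{Preliminaries}\label{Sec:Prelim}

\paragraph{2.1. The Extension Property.}
The sets $W(\ell,F)=\{\lambda\in L(G)\mid \lambda|_F=\ell|_F\}$, for finite $F\subseteq G$, form a base of the topology on $L(G)$. Following \cite{JOO}, we call $\bar d\in(\NN\cup\{0\})^n$ \emph{$(\ell,\bar a)$-consistent}, where $\bar a\in G^n$, if
\begin{equation}\label{Eq:cons}
|d_i-d_j|\le\ell(a_i^{-1}a_j)\le d_i+d_j\qquad\forall\, i,j.
\end{equation}
Consider the following condition on $\ell$.
\begin{enumerate}
\item[(EP)] Whenever $\bar d$ is $(\ell,\bar a)$-consistent, there is $g\in G$ with $\ell(g^{-1}a_i)=d_i$ for all $i$.
\end{enumerate}

\begin{prop}[{cf.\ \cite[Section 3]{JOO}}]\label{Prop:EP}
A length function $\ell$ on a countable group satisfies {\rm (EP)} if and only if it is a word length with Cayley graph isomorphic to $U$.
\end{prop}

\begin{proof}
For $h\ne1$, apply (EP) to $\bar a=(1,h)$ and $\bar d=(\ell(h)-1,1)$. Induction on $\ell(h)$ shows that $h$ is a product of $\ell(h)$ elements of length $1$. So (EP) implies that $\ell$ is a word length. By \cite{M}, a countable connected graph is isomorphic to $U$ if and only if it realizes every one-point metric extension of a finite set of its vertices that can be realized in some connected graph. Every finite metric space with integer distances embeds isometrically in a connected graph: join each pair of points by a new path of the right length. Hence, for word lengths, this condition is (EP).
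\end{proof}

\paragraph{2.2. Star graphs.}
Each edge of a star graph has an initial and a terminal \emph{half-edge}. The letter $x^{\e_j}$ in (\ref{Eq:w}) gives rise to one half-edge at each vertex: the initial half of $e_j$ at $\e_j$, and the terminal half of $e_{j-1}$ at $-\e_j$. Reversing a circuit inverts its label, and changing its base point conjugates the label. A cyclic shift of an equation changes neither the star graph nor the solutions.

\begin{lem}\label{Lem:crit}
Each of the following conditions implies that an equation is balanced.
\begin{enumerate}
\item[(a)] The edges can be partitioned into circuits whose labels are semi-central and have product $1$.
\item[(b)] For every cyclic shift of the equation, written as in (\ref{Eq:w}), there are $0=j_0<j_1<\cdots<j_t=m$ such that $\e_{j_s}=-\e_{j_{s-1}+1}$ for $s=1,\ldots,t$ and $c_{j_1}\cdots c_{j_t}=1$.
\end{enumerate}
\end{lem}

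\begin{proof}
In (a), permute the product cyclically to put any given circuit first. In (b), $e_{j_1}\cdots e_{j_t}$ is a circuit through $e_m$ with trivial label.
\end{proof}

We will use two known facts. If $G$ is countable and MIF, then for any non-trivial $w_1,\ldots,w_n\in G\ast\la x\ra$ there is $g\in G$ with $w_i(g)\ne1$ for all $i$ \cite[Proposition 5.3]{HO}. By Neumann's lemma \cite{Neu}, no group is covered by finitely many cosets of subgroups of infinite index.

\paragraph{2.3. Ultrafilters.}
For an ultrafilter $\q$, we write $(\forall^\q z)\,\phi(z)$ if $\{z\mid\phi(z)\}\in\q$. This quantifier commutes with negation and with finite conjunctions and disjunctions. It can be dropped if $\phi$ does not depend on $z$. Two such quantifiers need not commute, and we never change their order.

\section{Generic length functions on weakly MIF groups}\label{Sec:Gen}

\paragraph{3.1. Balanced equations create no shortcuts.}
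A \emph{weighted alphabet} is a finite set $\mathcal A$ of words in $G\cup\{x^{\pm1}\}$, called \emph{letters}, closed under inversion and equipped with weights $\wt(y)=\wt(y^{-1})\in\NN$. The weight of a word in $\mathcal A$ is the sum of the weights of its letters. We call a word \emph{polygonal} if the weight of each letter is at most the total weight of the remaining letters.

\begin{lem}\label{Lem:wt}
Let $\mathcal A$ be a weighted alphabet, let $M\in\NN$ exceed the weights of all letters, and let $g\in G$. Suppose that every word $V$ in $\mathcal A$ with at most $M$ letters and $V(g)=1$ is polygonal. Then there is $\lambda\in L(G)$ such that $\lambda(y(g))=\wt(y)$ for all $y\in\mathcal A$.
\end{lem}

\begin{proof}
Let $\lambda(h)$ be the minimum of $M$ and the weights of all words $V$ with $V(g)=h$. This is a length function, and $\lambda(y(g))\le\wt(y)$. If the inequality is strict, then $y(g)=V(g)$ for some $V$ with $\wt(V)<\wt(y)$. The word $y^{-1}V$ has at most $M$ letters, vanishes at $g$, and is not polygonal, a contradiction.
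\end{proof}

Fix $\ell\in L(G)$, a finite symmetric set $F\subseteq G$, a tuple $\bar a\in G^n$, and an $(\ell,\bar a)$-consistent tuple $\bar d\in\NN^n$. Let $\mathcal A$ consist of the \emph{constants} $f\in F\setminus\{1\}$, of weight $\ell(f)$, and the letters $x^{-1}a_i$ and $a_i^{-1}x$, of weight $d_i$. A word in $\mathcal A$ containing a non-constant letter determines an equation: we read it cyclically and multiply the elements of $G$ between consecutive occurrences of $x^{\pm1}$, without cancelling any of these occurrences.

\begin{lem}\label{Lem:poly}
If the equation determined by a word $V$ in $\mathcal A$ is balanced, then $V$ is polygonal.
\end{lem}

\begin{proof}
Each non-constant letter $(x^{-1}a_i)^{\pm1}$ of $V$ gives two half-edges. For the one at the vertex $-1$, put $\mu(\eta)=a_i$ and $\delta(\eta)=d_i$. For the one at the vertex $1$, put $\mu(\eta)=1$ and $\delta(\eta)=0$. Each constant of $V$ contributes to the label of exactly one edge, and we say that it \emph{lies on} this edge. An edge traversed from the half-edge $\eta$ to the half-edge $\eta'$ has label $\mu(\eta)v\mu(\eta')^{-1}$, where $v^{\pm1}$ is the product of the constants lying on it.

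For a circuit $T$, let $\kappa(T)$ be the sum of $\delta$ over its half-edges plus the total weight of the constants on its edges. For edge-disjoint circuits, the sum of the numbers $\kappa(T)$ is at most $\wt(V)$.

Let $T$ pass through the half-edges $\eta_1,\eta_1',\ldots,\eta_t,\eta_t'$, and let $\mu(\eta_s)v_s\mu(\eta_s')^{-1}$ be the label of its $s$-th edge. The label of $T$ is conjugate to
$$
P(T)=v_1\gamma_1\cdots v_t\gamma_t,\qquad\text{where }\gamma_s=\mu(\eta_s')^{-1}\mu(\eta_{s+1})
$$
and indices are taken modulo $t$. The half-edges $\eta_s'$ and $\eta_{s+1}$ are at the same vertex, so (\ref{Eq:cons}) gives
\begin{equation}\label{Eq:junc}
|\delta(\eta_s')-\delta(\eta_{s+1})|\le\ell(\gamma_s)\le\delta(\eta_s')+\delta(\eta_{s+1}).
\end{equation}
Hence $\ell(P(T))\le\kappa(T)$. If the label of $T$ is semi-central, all its conjugates equal $P(T)^{\pm1}$ and so have length at most $\kappa(T)$.

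Now let $y$ be a letter of $V$. If $y$ is a constant, let $e$ be the edge on which it lies. Otherwise, let $\eta$ be the half-edge of $y$ at $-1$ and let $e$ be the edge containing $\eta$. Take $T_0,\ldots,T_r$ as in Definition \ref{Def:bal}. Then $P(T_0)^{-1}$ is a product of conjugates of the labels of $T_1,\ldots,T_r$, so
$$
\ell(P(T_0))\le\kappa(T_1)+\cdots+\kappa(T_r)\le\wt(V)-\kappa(T_0).
$$
Consider the relation $v_1\gamma_1\cdots v_t\gamma_t\,P(T_0)^{-1}=1$ for $T_0$, with each $v_s$ split into constants. The length of any factor is at most the sum of the lengths of the others. If $y$ is a constant, then $y^{\pm1}$ is a factor, and we get $\wt(y)\le\wt(V)-\wt(y)$. Otherwise, $\eta$ and another half-edge $\eta^\ast$ define one of the factors $\gamma_s$. By (\ref{Eq:junc}),
$$
\delta(\eta)-\delta(\eta^\ast)\le\ell(\gamma_s)\le\wt(V)-\delta(\eta)-\delta(\eta^\ast).
$$
Since $\delta(\eta)=\wt(y)$, we again obtain $\wt(y)\le\wt(V)-\wt(y)$.
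\end{proof}

\paragraph{3.2. Genericity and topological transitivity.}
We combine these lemmas with the Baire category scheme of \cite{JOO}.

\begin{proof}[Proof of Theorem \ref{main1}]
Let $D(\bar a,\bar d)$ be the set of all $\ell\in L(G)$ for which (EP) holds for the given tuples $\bar a$ and $\bar d$. It is open, since both inconsistency and the equalities $\ell(g^{-1}a_i)=d_i$ for a given $g$ involve finitely many values of $\ell$. By Proposition \ref{Prop:EP}, property (U) will follow if each $D(\bar a,\bar d)$ is dense.

Take $\ell\in L(G)$ and a finite symmetric $F\subseteq G$. If $\bar d$ is not $(\ell,\bar a)$-consistent, then $\ell\in D(\bar a,\bar d)$. The same is true if $\bar d$ is consistent and some $d_i=0$, as we can take $g=a_i$. In the remaining case, form the alphabet $\mathcal A$ as above and let $M$ exceed the weights of its letters. Words with at most $M$ letters determine finitely many equations. Since $G$ is weakly MIF, some $g\in G$ solves none of the unbalanced ones. Let $V$ have at most $M$ letters and satisfy $V(g)=1$. If $V$ consists of constants, it is polygonal by the triangle inequality. Otherwise it is polygonal by Lemma \ref{Lem:poly}. Lemma \ref{Lem:wt} now gives $\lambda\in W(\ell,F)$ with $\lambda(g^{-1}a_i)=d_i$ for all $i$. This proves (U).

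If $z\ne1$ is semi-central, then $\ell\mapsto\ell(z)$ is a non-constant continuous invariant function on $L(G)$, so the conjugacy action is not topologically transitive.

Suppose that there is no such $z$. Then each edge in the star graph of a balanced equation lies on a circuit with trivial label. Given $\ell_0,\ell_1\in L(G)$ and a finite symmetric $F\subseteq G\setminus\{1\}$, consider the alphabet consisting of the letters $f$, of weight $\ell_0(f)$, and $x^{-1}fx$, of weight $\ell_1(f)$, for $f\in F$. A word whose letters are all of one kind is polygonal if it vanishes at some element of $G$. If a word $V$ contains both kinds, we group cyclically consecutive letters of the same kind and obtain an equation $x^{-1}c_1xc_2\cdots x^{-1}c_{m-1}xc_m$. All edges of its star graph are loops, and each vertex carries the letters of one kind. If this equation is balanced, every letter lies on a circuit with trivial label, and the triangle inequality for $\ell_0$ or $\ell_1$ shows that $V$ is polygonal. Choosing $g$ as before and applying Lemma \ref{Lem:wt}, we get $\lambda\in W(\ell_0,F)$ with $g\circ\lambda\in W(\ell_1,F)$.
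\end{proof}

\section{Groups with and without property (U)}\label{Sec:Ex}

\paragraph{4.1. Examples of weakly MIF groups.}
We need a version of the ping-pong lemma. Permutations act on the right.

\begin{lem}\label{Lem:pp}
Let $G\le\Sym(\Omega)$ and let $w$ be an equation (\ref{Eq:w}). Let $F\ne\{1\}$ be a symmetric subset of $G$ that contains $1$ and all products of at most $m$ of the elements $c_j$. Suppose that $\Omega_1,\Omega_{-1}\subseteq\Omega$ are disjoint and non-empty, put $\Omega_\ast=\Omega_1\cup\Omega_{-1}$, and assume the following.
\begin{enumerate}
\item[(P$_1$)] For $f\in F$ and $\e=\pm1$, either $f$ fixes $\Omega_\e$ pointwise or $\Omega_\e f\cap\Omega_\ast=\emptyset$.
\item[(P$_2$)] Each $f\in F\setminus\{1\}$ moves a point $o$ such that $oF\cap\Omega_\ast=\emptyset$.
\end{enumerate}
If $g\in\Sym(\Omega)$ satisfies $(\Omega\setminus\Omega_{-1})g\subseteq\Omega_1$ and $w(g)=1$, then $w$ is balanced.
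\end{lem}

\begin{proof}
Note that $(\Omega\setminus\Omega_{-\e})g^{\e}\subseteq\Omega_\e$ for both signs $\e$. We read $w$ from left to right and keep a \emph{current word} $f_0x^{\delta_1}f_1\cdots x^{\delta_k}f_k$, starting with $k=0$ and $f_0=1$. On reading $x^{\e_j}c_j$, we check whether $k\ge1$, $\e_j=-\delta_k$, and $f_k$ fixes $\Omega_{\delta_k}$ pointwise. If so, we delete $x^{\delta_k}f_k$ and replace $f_{k-1}$ with $f_{k-1}c_j$. If not, we append $x^{\e_j}c_j$. All the $f_i$ stay in $F$.

Let $oF\cap\Omega_\ast=\emptyset$; such points exist by (P$_2$). By (P$_1$) and induction on $i$, the current word always satisfies $of_0g^{\delta_1}\cdots f_{i-1}g^{\delta_i}\in\Omega_{\delta_i}$ for $1\le i\le k$. Consequently the deletions do not affect the image of $o$, and the final word, evaluated at $g$, fixes $o$. If the final word had $k\ge1$, we would get $of_k^{-1}\in\Omega_\ast$, which is false. So it equals $f_0$, and $f_0=1$ by (P$_2$). The steps $j_1<\cdots<j_t=m$ after which $k=0$ satisfy the condition of Lemma \ref{Lem:crit}(b), because $f_0=c_{j_1}\cdots c_{j_t}$. The argument applies equally to every cyclic shift of $w$.
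\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
(a) Finitely many equations with non-trivial images in $(G/K)\ast\la x\ra$ have a common non-solution. So it suffices to show that an equation $w$ with trivial image is balanced if it has a solution. By Lemma \ref{Lem:crit}(a), this follows from the claim that, for each $g\in G$, the edges can be partitioned into circuits with labels $z_1,\ldots,z_r\in K$ such that $w(g)=z_1\cdots z_r$. Since circuits can be reversed, the claim is invariant under cyclic shifts of $w$.

We use induction on $m$, which is even. By the normal form theorem for free products, there is $j<m$ with $\e_{j+1}=-\e_j$ and $c_j\in K$. If $m=2$, both edges are loops with labels in $K$, and $w(g)=c_1^{\pm1}c_2$. If $m\ge4$, we may assume that $j=2$. Let $w'=x^{\e_1}(c_1c_3)x^{\e_4}c_4\cdots x^{\e_m}c_m$. Its image is trivial and $w(g)=c_2^{\pm1}w'(g)$. In the partition for $w'$, replace the first edge with the path $e_1e_3$ and add the loop $e_2$ as a new circuit. This proves the claim.

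(b) Let $G=\bigoplus G_i$. Suppose that $w$ has trivial image in every $G_i\ast\la x\ra$. Let $j_1<\cdots<j_t=m$ be the indices $j$ with $\e_1+\cdots+\e_j=0$. Then $\e_{j_s}=-\e_{j_{s-1}+1}$, where $j_0=0$. The projection of $c_{j_1}\cdots c_{j_t}$ to $G_i$ is the coordinate at the identity of the image of $w$ in the wreath product $G_i\wr\la x\ra$, so it is trivial. The same holds for the cyclic shifts of $w$, so $w$ is balanced by Lemma \ref{Lem:crit}(b). Thus every unbalanced equation is non-trivial over some $G_i$. Given finitely many of them, we can choose a common non-solution coordinate by coordinate.

(c), (d) Let $\Omega$ be the set on which $G$ acts. Given unbalanced equations $w_1,\ldots,w_n$, choose a finite set $F$ as in Lemma \ref{Lem:pp} for all of them. For each $f\in F\setminus\{1\}$, pick a point $o_f$ moved by $f$, and let $\Sigma=\bigcup_f o_fF$. Condition (P$_2$) holds whenever $\Omega_\ast$ avoids the finite set $\Sigma$.

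In case (c), $\Omega$ is countably infinite. There is an infinite subset of $\Omega\setminus\Sigma$ whose points are all fixed by the same elements of $F$. It has an infinite subset $\Omega_\ast$ such that no element of $F$ takes a point of $\Omega_\ast$ to a different point of $\Omega_\ast$. Split $\Omega_\ast$ into infinite sets $\Omega_1$ and $\Omega_{-1}$; then (P$_1$) holds. Choose $g\in\Sym(\Omega)$ with $(\Omega\setminus\Omega_{-1})g=\Omega_1$. By Lemma \ref{Lem:pp}, $w_i(g)\ne1$ for all $i$. These inequalities are witnessed by finitely many values of $g$, and some element of $G$ takes the same values.

In case (d), finite sets and the boundaries of the closed sets ${\rm Fix}(f)$, $f\in F$, are nowhere dense. So we can choose points $\alpha_1$ and $\alpha_{-1}\notin\alpha_1F$ outside $\Sigma$ and these boundaries. Sufficiently small open neighborhoods $\Omega_{\pm1}$ of $\alpha_{\pm1}$ satisfy (P$_1$) and (P$_2$). By assumption, some $g\in G$ maps $\Omega\setminus\Omega_{-1}$ into $\Omega_1$. By Lemma \ref{Lem:pp}, it solves none of the $w_i$.

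(e) Let $G$ be infinite of exponent $2$. An equation with odd $m$ has a single solution. If $m$ is even and there is a solution, then $c_1\cdots c_m=1$. Both vertices have even degree $m$, so the edges can be partitioned into circuits, and Lemma \ref{Lem:crit}(a) applies. Thus each unbalanced equation has at most one solution.

Now let $G=A\rtimes\la t\ra$ with $t^2=1$; the proof for $G=A$ is the same, with all $s_j=0$ below. Define $s_j\in\{0,1\}$ by $c_1\cdots c_{j-1}\in At^{s_j}$ and let $\sigma=\sum_j(-1)^{s_j}\e_j$. For $g\in A$, we have $w(g)=g^\sigma c_1\cdots c_m$. If $\sigma\ne0$, the solutions in $A$ lie in one coset of $\{a\in A\mid a^\sigma=1\}$. This subgroup has infinite index, as $A$ has unbounded exponent. By Neumann's lemma, it remains to show that $w$ is balanced if $\sigma=0$ and $c_1\cdots c_m=1$.

In this case $c_j=t^{s_j}u_jt^{s_{j+1}}$ for all $j$ modulo $m$, where $u_j\in A$ and $u_1\cdots u_m=1$. Split the indices into pairs $\{j,k\}$ with $(-1)^{s_j}\e_j=-(-1)^{s_k}\e_k$. For each pair and at each vertex, join the half-edges of $x^{\e_j}$ and $x^{\e_k}$. This partitions the edges into circuits. At the junction corresponding to $\{j,k\}$, a circuit switches between traversing edges forwards and backwards exactly when $\e_j=\e_k$, that is, exactly when $t^{s_j}t^{s_k}=t$. Since $t$ inverts $A$, the label of each suitably oriented circuit is the product of the $u_j$ over its edges. Elements of $A$ are semi-central, so Lemma \ref{Lem:crit}(a) applies.
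\end{proof}

\paragraph{4.2. Necessary conditions.}
If $G$ has property (U), then the length functions satisfying (EP), and in particular the word lengths, are dense in $L(G)$.

\begin{lem}\label{Lem:FC}
If word lengths are dense in $L(G)$, then every element $z$ with finite conjugacy class is semi-central.
\end{lem}

\begin{proof}
Suppose not. Define $\ell\in L(G)$ by $\ell(z^{\pm1})=3$ and $\ell(g)=6$ for all other $g\ne1$. Some word length $|\cdot|_X$ agrees with $\ell$ on the conjugacy class of $z$. The subgroup $\{g\mid z^g=z^{\pm1}\}$ is proper, so it misses some $y\in X$. Then $6=|z^y|_X\le|z|_X+2=5$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $G$ be acylindrically hyperbolic with finite radical $K$. Then $G/K$ is acylindrically hyperbolic and has no non-trivial finite normal subgroups \cite{H}, so it is MIF \cite[Corollary 5.10]{HO}. If $K$ consists of semi-central elements, then $G$ is weakly MIF by Theorem \ref{main2}(a), and hence has (U). Conversely, (U) implies that $K$ consists of semi-central elements by Lemma \ref{Lem:FC}.

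Now let $G$ be virtually abelian. By Theorems \ref{main1} and \ref{main2}, we only need to show that if $G$ has (U), then it is one of the groups in Theorem \ref{main2}(e). Let $A$ be maximal among the abelian normal subgroups of finite index. If $b$ centralizes $A$, then $b$ is semi-central by Lemma \ref{Lem:FC}. So $\la A,b\ra$ is abelian and normal, and $b\in A$. Elements of $A$ are semi-central and $A$ is not a union of two proper subgroups, so each element of $G$ centralizes or inverts $A$. Hence either $G=A$, or $G=A\sqcup At$ for some $t$ inverting $A$. In the latter case, all elements of $At$ have the same square, so $|t^2|_X\le2$ for every generating set $X$. Since word lengths are dense, $t^2=1$.

It remains to exclude the case when $A$ has finite exponent $N>2$. Let $n\in\NN$ be minimal such that the subgroup $A^n=\{a^n\mid a\in A\}$ is finite. For every generating set $X$ of $G$, the group $A$ is generated by elements $a$ with $|a|_X\le2$. If $A^n\ne\{1\}$, every word length is therefore at most $2n$ at some non-trivial element of the finite set $A^n$, contradicting density. So $n=N$, and $A^{N/p}$ is infinite for each prime $p$ dividing $N$. By Pr\"ufer's theorem, $A$ is a direct sum of cyclic groups. It follows that $A$ contains a copy of $(\ZZ/N\ZZ)^N$, with basis $a_1,\ldots,a_N$.

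Let $P=\{a_1,\ldots,a_N\}$ if $G=A$, and $P=\{a_i,ta_i\mid 1\le i\le N\}$ otherwise. Put $Y=P^{-1}P$, $h=a_1\cdots a_N$, and $\ell=\min\{2|\cdot|_Y,N+1\}$. A product of $k$ elements of $Y$ that lies in $A$ is a product of $k$ elements of the form $a_i^{-1}a_j$. For it to equal $h$ with $2k\le N$, each $a_i$ would have to occur exactly once and with exponent $1$, which is impossible. Hence $\ell(h)=N+1$.

Suppose that $\lambda\in W(\ell,Y\cup\{h\})$ satisfies (EP). Then there is $g\in G$ with $\lambda(g^{-1}y)=1$ for all $y\in P$. We have $h=\prod_i(g^{-1}a_i)$ if $g\in A$, and $h=\prod_i(g^{-1}ta_i)$ otherwise. Thus $\lambda(h)\le N$, a contradiction.
\end{proof}

\begin{ex}\label{Ex:wr}
The group $G=\ZZ^3\wr\ZZ^3$ does not have property (U). Write $G=A\rtimes Q$, where $Q$ is free abelian with basis $\alpha,\beta,q$ and $A$ is the free $\ZZ Q$-module with basis $u,v,v'$. Let $a=v\alpha$, $b=v'\beta$, $P=\{1,u^{-1},a,b\}$, $Y=P^{-1}P$, and $h=a^{-1}quq^{-1}b$. Since $G/A$ and $A$ are abelian, every $g\in G$ satisfies
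$$
h=(a^{-1}g)\,q\,g^{-1}\,(ug)\,q^{-1}\,(g^{-1}b).
$$
Suppose that $\lambda$ satisfies (EP), $\lambda(q)=1$, and $\lambda\le4$ on $Y$. Choosing $g$ with $\lambda(g^{-1}y)=2$ for all $y\in P$, we get $\lambda(h)\le10$.

On the other hand, $h$ is not of the form $q^iy_1q^jy_2q^k$ with $y_1,y_2\in Y$. Indeed, the coordinates of $h$ at $u$, $v$, $v'$ are $\alpha^{-1}q$, $-\alpha^{-1}$, $\alpha^{-1}$. The images of $y_1,y_2$ in $Q$ would have to be $\alpha^{-1},\beta$ or $1,\alpha^{-1}\beta$ in some order. Setting $q=1$ in the coordinate at $u$ leaves only the possibility $y_1=a^{-1}u^{-r}$, $y_2=u^sb$ with $r,s\in\{0,1\}$. The coordinates at $v$ and $v'$ then force $i=j=0$, and the coordinate at $u$ becomes $(s-r)\alpha^{-1}\ne\alpha^{-1}q$.

Give weight $1$ to $q^{\pm1}$ and weight $4$ to the elements of $Y$, and let $\ell$ be the weighted word length truncated at $11$. Then $\ell(h)=11$, so no function in $W(\ell,Y\cup\{q,h\})$ satisfies (EP).
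\end{ex}

\section{Unbounded Cayley graphs}\label{Sec:Unb}

Throughout this section, $G$ is a countably infinite group. We call $G$ \emph{good} if it has a generating set $X$ and elements $g_n$ satisfying (\ref{Eq:indep}).

\paragraph{5.1. Shrinking generating sets.}
We first deal with two cases in which generating sets can be made thinner and thinner.

\begin{lem}\label{Lem:shrink}
Let $\mathcal P$ be a non-empty family of generating sets of $G$. Suppose that for all $Y\in\mathcal P$, finite $E\subseteq G$, and $n\in\NN$, there are $Y'\in\mathcal P$ and $g\in Y$ such that $Y\cap E\subseteq Y'\subseteq Y$ and $|g|_{Y'\cup E}>n$. Then $G$ is good.
\end{lem}

\begin{proof}
Let $G=\{h_1,h_2,\ldots\}$, $Y_0\in\mathcal P$, and $X_0=\emptyset$. At step $n$, choose a finite set $X_n$ with $X_{n-1}\subseteq X_n\subseteq Y_{n-1}$ and $h_n\in\la X_n\ra$. Apply the hypothesis to $Y_{n-1}$, $E=X_n\cup\{g_1,\ldots,g_{n-1}\}$, and $n$, and call the results $Y_n$ and $g_n$. Then $X_n\subseteq Y_n$. The set $X=\bigcup X_n$ generates $G$. Since $Y_n$ contains $X$ and all $g_i$ with $i>n$, we have (\ref{Eq:indep}).
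\end{proof}

In the situation of the next lemma, the existence of an unbounded Cayley graph also follows from \cite{LW}.

\begin{lem}\label{Lem:rf}
If $G$ has subgroups of arbitrarily large finite index, then $G$ is good.
\end{lem}

\begin{proof}
Let $\mathcal P$ consist of the generating sets that contain a normal subgroup of finite index. Let $Y\in\mathcal P$ contain such a subgroup $N$, and let $E$ and $n$ be given. After enlarging $E$, we may assume that $(Y\cap E)\cup N$ generates $G$. Choose a finite index normal subgroup $N'\le N$ of $G$ with $s=[N:N']$ so large that $(2|E|+2\log_2s+1)^n<s$. There is $Z\subseteq N$ with $|Z|\le\log_2s$ and $N=\la Z\cup N'\ra$. Then $Y'=(Y\cap E)\cup Z\cup N'$ belongs to $\mathcal P$. The elements $g$ with $|g|_{Y'\cup E}\le n$ meet fewer than $s$ cosets of $N'$, so they do not cover $N$. Lemma \ref{Lem:shrink} applies.
\end{proof}

From now on, we assume that the indices of finite index subgroups of $G$ are bounded. Then $G$ has a smallest subgroup $N$ of finite index. Let $T$ be a transversal of $N$. By Neumann's lemma, there is an ultrafilter $\p$ on $G$ containing the complements of all cosets of subgroups of infinite index. It is non-principal. If $A\in\p$, then $\la A\ra\in\p$, so $\la A\ra$ has finite index and contains $N$. Thus
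\begin{equation}\label{Eq:gen}
\la A\cup T\ra=G\qquad\forall\, A\in\p.
\end{equation}
For $k\in\NN$ and a finite set $E\subseteq G$, let
$$
B_k(E)=\{g\in G\mid |g|_{A\cup E}\le k\text{ for all }A\in\p\}.
$$

\begin{lem}\label{Lem:small}
If none of the sets $B_k(E)$ belongs to $\p$, then $G$ is good.
\end{lem}

\begin{proof}
Let $\mathcal P=\{Y\in\p\mid T\subseteq Y\}$. By (\ref{Eq:gen}), it consists of generating sets. Let $Y\in\mathcal P$, $E$, and $n$ be given; we may assume that $T\subseteq E$. Pick $g\in Y\setminus B_n(E)$ and $A\in\p$ with $|g|_{A\cup E}>n$. Then $Y'=Y\cap(A\cup E)$ is as required in Lemma \ref{Lem:shrink}.
\end{proof}

\paragraph{5.2. Splitting elements into shares.}
We are left with the case when $C=B_k(E_0)\in\p$ for some $k$ and some finite $E_0$. We may assume that $T\subseteq E_0$, so that $E_0\cup C$ generates $G$. We regard $\p$ as an ultrafilter on $C$. In unions, we identify a tuple with the set of its coordinates.

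Let $h\in C$. By the definition of $C$, the sets
$$
\{(z_1,\ldots,z_k)\mid z_1,\ldots,z_k\in A,\ h\in\la E_0\cup\{z_1,\ldots,z_k\}\ra\},\qquad A\in\p,\ A\subseteq C,
$$
are non-empty. They are closed under finite intersections, so they belong to an ultrafilter on the set of $k$-tuples of elements of $C$. We denote the corresponding quantifier by $\forall_h^1$. Inductively, we define an ultrafilter quantifier $\forall_h^d$ on $k^d$-tuples of elements of $C$. Divide a $k^{d+1}$-tuple $\bar u$ into $k$ blocks $\bar u_1,\ldots,\bar u_k$ of size $k^d$, and let $(\forall_h^{d+1}\bar u)\,\phi(\bar u)$ mean
\begin{equation}\label{Eq:rec}
(\forall_h^1\bar z)\,(\forall_{z_1}^d\bar u_1)\cdots(\forall_{z_k}^d\bar u_k)\ \phi(\bar u_1,\ldots,\bar u_k).
\end{equation}
Fix an element $h_\ast\in C$ and abbreviate $\forall^d_{h_\ast}$ to $\forall^d_\ast$.

\begin{lem}\label{Lem:share}
For all $d\in\NN$ and $h\in C$, the following hold.
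\begin{enumerate}
\item[(a)] $(\forall_h^d\bar u)\ h\in\la E_0\cup\bar u\ra$.
\item[(b)] If $A\in\p$, then $(\forall_h^d\bar u)\ \bar u\subseteq A$.
\item[(c)] If a property $\phi(\bar u)$ depends on at most $d$ coordinates of $\bar u$, then $(\forall_h^d\bar u)\,\phi$ is equivalent to $(\forall_\ast^d\bar u)\,\phi$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (a) and (b) hold for $d=1$ by construction and follow for all $d$ from (\ref{Eq:rec}). By (b), for every property $\psi$ of elements of $C$ and every $i$,
\begin{equation}\label{Eq:marg}
(\forall_h^1\bar z)\,\psi(z_i)\iff(\forall^\p z)\,\psi(z).
\end{equation}
This gives (c) for $d=1$. Assume (c) for $d$, and let $\phi$ depend only on a set $S$ of at most $d+1$ coordinates of a $k^{d+1}$-tuple. We show that the truth value of (\ref{Eq:rec}) does not depend on $h$.

\noindent{\it Case 1.} Suppose that $S$ is contained in the $i$-th block. The quantifiers over the other blocks can be dropped. Then (\ref{Eq:rec}) becomes $(\forall_h^1\bar z)\,\psi(z_i)$, where $\psi(z)$ stands for $(\forall_z^d\bar u_i)\,\phi$. By (\ref{Eq:marg}), this does not depend on $h$.

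\noindent{\it Case 2.} Otherwise, $S$ has at most $d$ coordinates in each block. For fixed $\bar z$ and $\bar u_1,\ldots,\bar u_{i-1}$, the formula following $(\forall_{z_i}^d\bar u_i)$ depends on at most $d$ coordinates of $\bar u_i$. By the inductive hypothesis, we can replace $\forall_{z_i}^d$ with $\forall_\ast^d$ for $i=k,\ldots,1$ in turn. The resulting formula no longer involves $\bar z$, so the quantifier $\forall_h^1$ can be dropped.
\end{proof}

For $d\in\NN$ and a finite set $E\subseteq G$, let
$$
R_d(E)=\left\{g\in G\;\middle|\;(\forall_\ast^d\bar u_1)\cdots(\forall_\ast^d\bar u_d)\ \ |g|_{E\cup\bar u_1\cup\cdots\cup\bar u_d}\le d\right\}.
$$
This set increases with $E$ and contains all $g$ with $|g|_E\le d$.

\begin{lem}\label{Lem:R}
The set $R_d(E)$ is finite. If $g\notin R_d(E)$, then
\begin{enumerate}
\item[(a)] $(\forall_h^n\bar u)\ g\notin R_d(E\cup\bar u)$ for all $n\ge d$ and all $h\in C$;
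\item[(b)] $(\forall^\p z)\ g\notin R_d(E\cup\{z\})$.
\end{enumerate}
\end{lem}

\begin{proof}
There are finitely many formal group words of length at most $d$ in the elements of $E$ and the coordinates of $\bar u_1,\ldots,\bar u_d$. Ultrafilter quantifiers commute with finite disjunctions. So for each $g\in R_d(E)$, a single such word $v$ satisfies
$$
(\forall_\ast^d\bar u_1)\cdots(\forall_\ast^d\bar u_d)\ \ v(\bar u_1,\ldots,\bar u_d)=g.
$$
The word $v$ determines $g$, and therefore $R_d(E)$ is finite.

We prove (a) by induction on $n$, for all $E$ and $h$ at once. Let $n=d$ and suppose that the conclusion fails, so that $(\forall_h^d\bar u_0)\ g\in R_d(E\cup\bar u_0)$. As above, there is a single word $v$ of length at most $d$ such that
$$
(\forall_h^d\bar u_0)\,(\forall_\ast^d\bar u_1)\cdots(\forall_\ast^d\bar u_d)\ \ v(\bar u_0,\ldots,\bar u_d)=g.
$$
Since $v$ involves at most $d$ coordinates of $\bar u_0$, Lemma \ref{Lem:share}(c) allows us to replace $\forall_h^d$ with $\forall_\ast^d$. One of the $d+1$ tuples does not occur in $v$. Dropping its quantifier, we obtain $g\in R_d(E)$, a contradiction.

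Now assume (a) for some $n\ge d$. For any $\bar z$, applying it $k$ times in succession gives
$$
(\forall_{z_1}^n\bar u_1)\cdots(\forall_{z_k}^n\bar u_k)\ \ g\notin R_d(E\cup\bar u_1\cup\cdots\cup\bar u_k).
$$
By (\ref{Eq:rec}), this yields (a) for $n+1$.

If (b) fails, then $A=\{z\mid g\in R_d(E\cup\{z\})\}$ belongs to $\p$. By Lemma \ref{Lem:share}(b) and monotonicity, $(\forall_\ast^d\bar u)\ g\in R_d(E\cup\bar u)$. This contradicts (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
By Lemmas \ref{Lem:rf} and \ref{Lem:small}, we may assume that we are in the setting of Section 5.2. Let $C=\{h_1,h_2,\ldots\}$. We construct finite sets $E_0=X_0\subseteq X_1\subseteq\cdots$ and elements $g_1,g_2,\ldots$ such that $h_n\in\la X_n\ra$ and
\begin{equation}\label{Eq:inv}
g_j\notin R_j\big(X_n\cup\{g_i\mid i\le n,\ i\ne j\}\big)\qquad\text{for all }j\le n.
\end{equation}

Suppose that $X_{n-1}$ and $g_1,\ldots,g_{n-1}$ have been chosen. The set $R_n(X_{n-1}\cup\{g_1,\ldots,g_{n-1}\})$ is finite and $\p$ is non-principal. By Lemma \ref{Lem:R}(b), we can choose $g_n$ outside this set so that the $n-1$ earlier conditions survive the addition of $g_n$. Then (\ref{Eq:inv}) holds with $X_{n-1}$ in place of $X_n$. By Lemmas \ref{Lem:R}(a) and \ref{Lem:share}(a), the tuples $\bar u$ such that $X_n=X_{n-1}\cup\bar u$ satisfies (\ref{Eq:inv}) and $h_n\in\la X_n\ra$ form a member of the ultrafilter defining $\forall^n_{h_n}$. Any such tuple completes the step.

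The set $X=\bigcup X_n$ generates $\la E_0\cup C\ra=G$. Suppose that $g_j$ has length at most $j$ with respect to $X\cup\{g_i\mid i\ne j\}$. Then the same holds with respect to $X_n\cup\{g_i\mid i\le n,\ i\ne j\}$ for some $n\ge j$, contrary to (\ref{Eq:inv}). This proves (\ref{Eq:indep}). In particular, $|g_n|_X>n$ for all $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:many}]
For $I\subseteq\NN$, let $\ell_I$ be the word length with respect to $X\cup\{g_n\mid n\notin I\}$. If $n\in I\setminus J$, then $\ell_I(g_n)>n$ and $\ell_J(g_n)=1$. So $\ell_I\not\preccurlyeq\ell_J$ whenever $I\setminus J$ is infinite. It remains to take $2^{\aleph_0}$ infinite subsets of $\NN$ with pairwise finite intersections.
\end{proof}

Theorem \ref{main4} has no hypothesis left to remove, but Theorem \ref{main1} is only known to be optimal for the classes in Theorem \ref{main3}. This leaves the following question.

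\begin{prob}
Is every countable group with property {\rm (U)} weakly MIF? Is this true at least for solvable groups?
\end{prob}

\end{document}
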